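\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inn}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{On prescribing the entire Laplace spectrum\\ of an open manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every strictly increasing, unbounded sequence of positive numbers whose gaps shrink sufficiently fast is the entire positive Laplace spectrum of a complete Riemannian metric of finite volume, on every open manifold of dimension at least three. The required rate depends neither on the manifold nor on its dimension. We thereby obtain a single discrete spectrum which is shared by a) all such open manifolds, with complete metrics, and b) all closed connected manifolds of dimension at least three, with metrics that are smooth outside one point.
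\end{abstract}

\section{Introduction}

A theorem of Colin de Verdi\`ere \cite{CdV87} states that on a closed connected manifold of dimension at least three, any finite sequence $0<\mu_1\le\dots\le\mu_k$ is the beginning of the positive Laplace spectrum of some Riemannian metric. Lohkamp \cite{Lohkamp} showed that the volume can be prescribed at the same time. Behind these results lies the existence half of the inverse spectral problem, which asks which infinite sequences occur as entire spectra. For Sturm--Liouville operators this is the subject of Gelfand--Levitan theory \cite{GL}. In higher dimensions we know of no earlier theorem that allows one to prescribe all eigenvalues of a Riemannian Laplacian.

On a closed manifold, Weyl's law and the heat and wave trace expansions put infinitely many conditions on such a sequence. We consider the problem on \emph{open} manifolds, that is, connected noncompact smooth manifolds without boundary. These carry complete metrics with discrete spectrum, cf.\ \cite{Baider}. Here too the sequence is not arbitrary, as it must not be too sparse (Remark \ref{rem:necessary}). Our main result, proved in Section \ref{sec:limit}, is that sufficiently dense sequences meet no obstruction at all.

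\begin{thm}\label{thm:main}
There is a nonincreasing function $\delta\colon(0,\infty)\to(0,1]$ with the following property. Let $0=\mu_0<\mu_1<\mu_2<\dots$ tend to infinity, and assume that
\begin{equation}\label{eq:dense}
\mu_{j+1}-\mu_j\le\delta(\mu_j)\qquad\text{for all sufficiently large }j.
\end{equation}
Then every open manifold of dimension $n\ge3$ carries a smooth complete Riemannian metric of finite volume whose Laplacian has discrete spectrum, with eigenvalues exactly $\mu_0,\mu_1,\mu_2,\dots$, each of multiplicity one.
\end{thm}

Sequences satisfying \eqref{eq:dense} exist, and any sequence of positive numbers increasing to infinity is a subsequence of one. Hence we obtain

\begin{cor}\label{cor:iso}
There is one discrete spectrum which is realized by a complete metric of finite volume on every open manifold of dimension at least three.
\end{cor}

Within this class one can therefore hear neither the dimension, nor orientability, nor any homotopy invariant, nor the smooth structure. For example, all exotic $\RR^4$'s are isospectral to $\RR^3$ for suitable complete metrics. In contrast to Sunada's method \cite{Sunada}, the construction uses no symmetry.

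The closest earlier results on infinite spectral data that we know concern Neumann Laplacians of domains with infinitely many rooms and passages. Hempel, Seco and Simon \cite{HSS} prescribe the essential spectrum, and Hempel, Kriecherbauer and Plankensteiner \cite{HKP} prescribe a bounded part of the discrete spectrum. As in those papers, we create eigenvalues one at a time by attaching small resonators. The difficulty is that the underlying manifold, and each resonator, brings along infinitely many further eigenvalues. These cannot be pushed to infinity, so every one of them has to be moved exactly onto a member of the given sequence.

In Section \ref{sec:cylinders} we show that a thin cylinder in the manifold allows any finite number of eigenvalues to be moved independently. In Section \ref{sec:construction} we enlarge a compact manifold and insert one eigenvalue while keeping finitely many others fixed. A compactness argument then shows that the distance by which eigenvalues can be moved is bounded below independently of the sequence to be realized. In Section \ref{sec:extensions} we obtain the same spectra on closed manifolds, allowing one singular point.

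Theorem \ref{thm:main} falls short of a characterization of all spectra: the function $\delta$ is not explicit, and we treat neither multiple eigenvalues nor surfaces. It also says nothing about smooth metrics on closed manifolds.

\section{Preliminaries}

Throughout, $n\ge3$. Metrics are smooth and eigenfunctions are real.

\subsection{Eigenvalues of compact pieces}

A \emph{piece} is a compact connected $n$-manifold $K$ with nonempty boundary. For a metric $g$ on $K$ we denote the Neumann and Dirichlet eigenvalues by
\[
0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\dots,\qquad \lambda^D_0(g)\le\lambda^D_1(g)\le\dots.
\]
Unless stated otherwise, eigenvalues and eigenfunctions refer to the Neumann problem. The min-max principle gives
\begin{equation}\label{eq:quasi}
e^{-\eps}g\le g'\le e^{\eps}g\quad\Longrightarrow\quad e^{-(n+1)\eps}\lambda_j(g)\le\lambda_j(g')\le e^{(n+1)\eps}\lambda_j(g),
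\end{equation}
and likewise for $\lambda_j^D$. This remains valid for continuous metrics.

We use two further classical facts. By unique continuation \cite{Aronszajn}, an eigenfunction does not vanish on any nonempty open set. By the Poincar\'e--Miranda theorem \cite{Miranda}, a continuous map from a product of $l$ compact intervals to $\RR^l$ has a zero if, for each $i$, its $i$-th component is positive on one of the two $i$-th faces and negative on the other.

\subsection{Variation of eigenvalues}\label{subsec:variation}

To an eigenfunction $\phi$ with eigenvalue $\lambda$ we associate the tensor
\[
T_\phi=d\phi\otimes d\phi-\tfrac12\big(|d\phi|^2-\lambda\phi^2\big)g.
\]
Let $h$ be a symmetric $2$-tensor with compact support in $\inn K$. By analytic perturbation theory \cite[Chapter VII]{Kato} and Berger's variation formula \cite{Berger}, the eigenvalues of $g+sh$ near $\lambda$ are $\lambda+sm_i+O(s^2)$. Here the $m_i$ are the eigenvalues, with respect to the $L^2$ norm, of the quadratic form
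\begin{equation}\label{eq:variation}
\phi\longmapsto-\int_K\langle h,T_\phi\rangle
\end{equation}
on the $\lambda$-eigenspace. A simple eigenvalue depends smoothly on finitely many parameters in the metric, and its eigenspace in $H^1(K)$ depends continuously on the metric.

The following notion is the case of simple eigenvalues of the transversality condition used in \cite{CdV87,CdV88}.

\begin{defn}
A metric $g$ on a piece is \emph{$k$-regular} if $\lambda_0(g)<\dots<\lambda_k(g)<\lambda_{k+1}(g)$ and if, for eigenfunctions $\phi_1,\dots,\phi_k$ belonging to $\lambda_1(g),\dots,\lambda_k(g)$, the tensors $T_{\phi_1},\dots,T_{\phi_k}$ are linearly independent.
\end{defn}

Every metric is $0$-regular, and $k$-regularity is an open condition in the $C^\infty$ topology.

\begin{lem}\label{lem:family}
Let $g$ be $k$-regular. For small $\eta>0$ there is a smooth family of $k$-regular metrics $g_t$, $t\in[-\eta,\eta]^k$, all equal to $g$ near $\partial K$, with $g_0=g$ and $\lambda_j(g_t)=\lambda_j(g)+t_j$ for $1\le j\le k$.
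\end{lem}

\begin{proof}
Choose tensors $h_1,\dots,h_k$ with compact support in $\inn K$ which are dual to the $T_{\phi_j}$. Then apply the inverse function theorem to the first $k$ positive eigenvalues of $g+\sum s_jh_j$.
\end{proof}

\section{Thin cylinders}\label{sec:cylinders}

A \emph{$\rho$-cylinder} in $(K,g)$ is an open subset of $\inn K$ isometric to $J\times S^{n-1}_\rho$, where $J$ is an open interval and $S^{n-1}_\rho$ is the round sphere of radius $\rho$. Squares of Dirichlet eigenfunctions of a generic domain are linearly independent \cite{PS}. We need a related statement that holds without genericity, since some of our eigenvalues are not allowed to move.

\begin{lem}\label{lem:independent}
Let $\phi_1,\dots,\phi_k$ be eigenfunctions with pairwise distinct eigenvalues in $(0,\rho^{-2})$. Let $S$ be zero, or a linear combination of tensors $T_\psi$ where the $\psi$ belong to one further eigenvalue in this interval. If $\sum_jc_jT_{\phi_j}+S=0$ on a $\rho$-cylinder, then all $c_j$ vanish.
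\end{lem}

\begin{proof}
Let $Y_i$ be a real orthonormal eigenbasis of $S^{n-1}_\rho$, with eigenvalues $0=\nu_0<\nu_1\le\dots$. Distinct values among the $\nu_i$ differ by at least $(n-1)\rho^{-2}$. On the cylinder, an eigenfunction with eigenvalue $\lambda\in(0,\rho^{-2})$ has the form
\[
\phi=\sum_iu_i(s)Y_i,\qquad u_i(s)=\alpha_ie^{\kappa_is}+\beta_ie^{-\kappa_is},\qquad\kappa_i^2=\nu_i-\lambda .
\]
Here $\kappa_0$ is imaginary, while for $i\ge1$ we have $\kappa_i>0$ and $\alpha_i,\beta_i\in\RR$. The number $\kappa_i^2$ is nonzero and determines both $\nu_i$ and $\lambda$.

Take the trace of $T_\phi$ over the directions tangent to the sphere and integrate it over $\{s\}\times S^{n-1}_\rho$. The result is
\begin{multline}\label{eq:series}
-\frac12\sum_i\Big((n-1)\big(u_i'^2-\lambda u_i^2\big)+(n-3)\nu_iu_i^2\Big)\\
=\mathrm{const}+\sum_i\big((n-1)\lambda-(n-2)\nu_i\big)\big(\alpha_i^2e^{2\kappa_is}+\beta_i^2e^{-2\kappa_is}\big).
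\end{multline}
The factor $(n-1)\lambda-(n-2)\nu_i$ is positive for $i=0$ and negative for $i\ge1$. Since $\phi$ is smooth and
\[
u_i'^2+\kappa_i^2u_i^2=2\kappa_i^2\big(\alpha_i^2e^{2\kappa_is}+\beta_i^2e^{-2\kappa_is}\big),
\]
the series converges absolutely for each $s\in J$. It thus defines a holomorphic function on the strip $\operatorname{Re}s\in J$, and converges uniformly on each vertical line.

Our relation gives a linear combination of such series that vanishes on $J$, hence on the strip. On a vertical line the terms with real exponent have a bounded sum. The finitely many terms with nonzero imaginary exponent form a combination of real exponentials in $\operatorname{Im}s$, which is bounded only if its coefficients vanish. What remains is a uniformly convergent trigonometric series in $\operatorname{Im}s$, and taking mean values shows that its coefficients vanish as well.

Different eigenvalues contribute different nonzero exponents. So if $c_j\ne0$, then for $\phi=\phi_j$ and each value $\nu$ we get $\sum_{\nu_i=\nu}\alpha_i^2=\sum_{\nu_i=\nu}\beta_i^2=0$. For $\nu=0$ these sums have one term, and for $\nu>0$ they are sums of real squares. Hence $\phi_j$ vanishes on the cylinder, contradicting unique continuation.
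\end{proof}

We combine this with the usual splitting argument for multiple eigenvalues, cf.\ \cite{Uhlenbeck,BU}.

\begin{prop}\label{prop:regular}
Suppose that $(K,g)$ contains a $\rho$-cylinder and that $\lambda_0(g)<\dots<\lambda_k(g)<\lambda_{k+1}(g)$. Let $k'\ge k$ satisfy $\lambda_{k'}(g)<\rho^{-2}$. Then every $C^\infty$ neighbourhood of $g$ contains a $k'$-regular metric with the same eigenvalues $\lambda_1,\dots,\lambda_k$.
\end{prop}

\begin{proof}
If $k'=k$, then $g$ itself is $k$-regular by Lemma \ref{lem:independent}. By induction on $k'-k$ it suffices to make $\lambda_{k+1}$ simple by an arbitrarily small perturbation which preserves $\lambda_1,\dots,\lambda_k$ and some shorter $\rho$-cylinder.

Suppose that $\psi,\psi'$ are orthonormal eigenfunctions for $\lambda_{k+1}$. Divide the cylinder into two shorter ones and call one of them $U$. If $T_\psi=T_{\psi'}$ on $U$, then $d\psi\otimes d\psi-d\psi'\otimes d\psi'$ is pointwise a multiple of $g$. As its rank is at most $2<n$, it vanishes. It follows that $\psi^2=\psi'^2$ on $U$, so one of $\psi\pm\psi'$ vanishes on an open set, which is impossible. Together with Lemma \ref{lem:independent}, this shows that
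\[
T_{\phi_1},\ \dots,\ T_{\phi_k},\ T_\psi-T_{\psi'}
\]
are linearly independent on $U$. Let $h_1,\dots,h_k,h$ be dual tensors with compact support in $U$.

The implicit function theorem gives $t_j(s)=O(s^2)$ such that $\lambda_1,\dots,\lambda_k$ are constant along $g+sh+\sum t_j(s)h_j$. The form \eqref{eq:variation} takes different values on $\psi$ and $\psi'$, and by \eqref{eq:quasi} the terms $t_j(s)h_j$ change each eigenvalue only by $O(s^2)$. Hence the multiplicity of $\lambda_{k+1}$ drops for small $s\neq0$. The other cylinder is untouched, so we may repeat this until $\lambda_{k+1}$ is simple.
\end{proof}

\section{Construction of the metrics}\label{sec:construction}

\subsection{Attaching a thin shell}

\begin{defn}
Let $K\subset\inn K'$ be pieces and let $\tau,\eps>0$. A metric on $K'$ is \emph{$(\tau,\eps)$-thin outside $K$} if
\begin{enumerate}
\item $K'\setminus K$ has volume less than $\eps$,
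\item every component of $\partial K'$ has intrinsic diameter less than $\eps$, and
\item $\partial K'$ has distance greater than $\tau$ from $K$, while every point of $K'$ has distance less than $\tau+\eps$ from $K$.
\end{enumerate}
\end{defn}

Recovering the Neumann spectrum of a domain by shrinking its complement is an idea from \cite{CdV86}. The following version keeps the complement long, which will give completeness.

\begin{lem}\label{lem:shell}
Let $K\subset\inn K'$ be pieces, $g$ a metric on $K$, and $\tau>0$. There are metrics $\gamma_A$, $A\ge1$, on $W=K'\setminus\inn K$, each containing a Euclidean ball at distance greater than $\tau$ from $K$, with the following property. For every metric $\tilde g$ on $K$ that equals $g$ near $\partial K$, the metric $\tilde g\cup\gamma_A$ is smooth, it is $(\tau,\eps)$-thin outside $K$ for any given $\eps$ once $A$ is large, and
\[
\lim_{A\to\infty}\lambda_j(\tilde g\cup\gamma_A)=\lim_{A\to\infty}\lambda^D_j(\tilde g\cup\gamma_A)=\lambda_j(\tilde g)\qquad\text{for all }j\ge0.
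\]
\end{lem}

\begin{proof}
Put $Y=\partial K$ and write $g=dt^2+h_t$, $t\le0$, in normal coordinates near $Y$. Extend these coordinates to a collar $[0,\tau+1]\times Y\subset W\cap\inn K'$. Extend $h_t$ smoothly to $t\in[0,\tau]$ so that it is constant near $\tau$. On $P=W\setminus([0,\tau)\times Y)$ fix a metric $g_P$ which equals $dt^2+h_\tau$ near $\{\tau\}\times Y$ and is Euclidean on some interior ball. With $\sigma=e^{-A\tau}$, we set
\[
\gamma_A=dt^2+e^{-2At}h_t\quad\text{on }[0,\tau]\times Y,\qquad\gamma_A=\sigma^2\Phi^*g_P\quad\text{on }P.
\]
Here $\Phi$ is a diffeomorphism of $P$ that multiplies $t-\tau$ by $\sigma^{-1}$ near $\{\tau\}\times Y$, so that $\gamma_A$ is continuous. To make it smooth, replace $e^{-2At}$ by a function which has the same end values, is constant near both ends, and differs from it by a factor of at most $1+1/A$. By \eqref{eq:quasi} this does not affect the limits, so we ignore it below. Thinness is clear from the construction.

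For the upper bound, let $\phi$ lie in the span of the first $j+1$ eigenfunctions of $\tilde g$ and have norm one. Extend it to $W$ by $\chi(t)\phi|_Y$, where $\chi=1$ on $[0,a]$, $\chi$ is linear on $[a,2a]$ and zero afterwards, and $a=A^{-1/2}<\tau/2$. The extension vanishes near $\partial K'$. Since $n\ge3$, its energy on $W$ is at most
\[
C\int_0^{2a}\big(e^{-(n-1)At}\chi'^2+e^{-(n-3)At}\chi^2\big)\,dt\le C\big(a^{-1}e^{-2Aa}+2a\big)\longrightarrow0.
\]
Hence $\limsup\lambda_j^D(\tilde g\cup\gamma_A)\le\lambda_j(\tilde g)$.

For the lower bound, put $B=(n-1)A$. Integrating the derivative of $v^2e^{-Bt}$ gives, for any smooth function $v$ of one variable,
\[
v(\tau)^2e^{-B\tau}+\frac B2\int_0^\tau v^2e^{-Bt}\,dt\le v(0)^2+\frac2B\int_0^\tau v'^2e^{-Bt}\,dt .
\]
We integrate this over $Y$ and use the trace theorem on $K$. For $u\in H^1(K')$ this yields
\[
\|u\|^2_{L^2(\{\tau\}\times Y)}+A\|u\|^2_{L^2([0,\tau]\times Y)}\le C\|u\|^2_{H^1(K')},
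\]
with all norms taken in $\tilde g\cup\gamma_A$ and $C$ independent of $A$. Every component of $P$ meets $\{\tau\}\times Y$, because $K'$ is connected. So the Friedrichs inequality for $g_P$, rescaled by $\sigma$, reads
\[
\|u\|^2_{L^2(P)}\le C\big(\sigma\|u\|^2_{L^2(\{\tau\}\times Y)}+\sigma^2\|du\|^2_{L^2(P)}\big).
\]
Altogether $\|u\|^2_{L^2(W)}\le o(1)\|u\|^2_{H^1(K')}$. On the span of the first $j+1$ eigenfunctions of $\tilde g\cup\gamma_A$, whose eigenvalues are bounded by the previous paragraph, restriction to $K$ therefore preserves the $L^2$ norm up to a factor $1-o(1)$. It does not increase the energy. Hence $\lambda_j(\tilde g)\le\liminf\lambda_j(\tilde g\cup\gamma_A)$, and the lemma follows because $\lambda_j\le\lambda_j^D$.
\end{proof}

\subsection{Inserting a resonator}

We use a rotationally symmetric version of the rooms and passages in \cite{HSS,HKP}. Fix a smooth nondecreasing function $b$ on $[0,\infty)$ with $b(s)=s$ near $0$ and for $s\ge6$, and with $b=1$ on $[2,5]$. Fix also a smooth function $\zeta$ with support in $(3,5)$ which equals $1$ on $[7/2,9/2]$ and is monotone on $[3,4]$ and on $[4,5]$.

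Suppose that the interior of $(K,g)$ contains a Euclidean ball $B_R$. For small $\rho>0$ and $\theta\in[0,1)$, let $g^{\rho,\theta}$ be obtained by replacing the metric on $B_R$, in polar coordinates, by
\[
ds^2+w(s)^2g_{S^{n-1}},\qquad w(s)=\rho\,b(s/\rho)\big(1-\theta\zeta(s/\rho)\big).
\]
This metric equals $g$ outside $B_{6\rho}$, and $\{2\rho<s<3\rho\}$ is a $\rho$-cylinder. Put $r=\sqrt\rho$, assume $6\rho<r<R/2$, and let $\omega(\rho,\theta)$ be the lowest Dirichlet eigenvalue of $(B_r,g^{\rho,\theta})$. It is continuous in $\theta$.

\begin{lem}\label{lem:resonator}
\begin{enumerate}
\item We have $\omega(\rho,0)\ge1/\rho$, and $\omega(\rho,\theta)\to0$ as $\theta\to1$. All other Dirichlet eigenvalues of $(B_r,g^{\rho,\theta})$ are at least $1/\rho$.
\item Let $\xi_0\le\xi_1\le\dots$ be the list of all $\lambda_j(g)$ together with $\omega(\rho,\theta)$. For each $j$ we have $\lambda_j(g^{\rho,\theta})-\xi_j\to0$ as $\rho\to0$, uniformly in $\theta$. The same holds with $\lambda^D_j$ in place of $\lambda_j$ throughout.
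\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $w\le r$ on $B_r$, functions with mean zero on every sphere have Rayleigh quotient at least $(n-1)r^{-2}$. For radial functions, consider a subinterval of $[0,r]$ on which $w$ is monotone. If $v$ vanishes at an endpoint where $w$ is maximal, the Cauchy--Schwarz inequality gives
\[
\int v^2w^{n-1}\le r^2\int v'^2w^{n-1}
\]
on that interval. For $\theta=0$ this applies to $[0,r]$. For any $\theta$ it applies to $[0,3\rho]$, $[3\rho,4\rho]$ and $[4\rho,r]$, once we impose the single extra condition $v(3\rho)=0$. This proves both lower bounds. Finally, take the radial function which is $1$ up to $s=7\rho/2$ and decreases linearly to $0$ at $s=9\rho/2$. Its Rayleigh quotient tends to $0$ as $\theta\to1$.

(ii) Note that $\xi_j\le\lambda_j(g)$ is bounded. Imposing a Dirichlet condition on $\partial B_r$ can only increase the eigenvalues. The eigenvalues of $K\setminus B_r$ with this condition tend to those of $(K,g)$, because a point has zero capacity. Hence $\lambda_j(g^{\rho,\theta})\le\xi_j+o(1)$.

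Conversely, let $\alpha$ be $0$ on $B_{6\rho}$, equal to $\pi/2$ outside $B_r$, and affine in $\log s$ in between. The map $u\mapsto(u\sin\alpha,u\cos\alpha)$ sends $H^1(K,g^{\rho,\theta})$ to $H^1(K,g)\oplus H^1_0(B_r,g^{\rho,\theta})$ and preserves the $L^2$ norm. It increases the energy by
\[
\int|d\alpha|^2u^2=\frac{\pi^2}{4\log^2(r/6\rho)}\int_{B_r\setminus B_{6\rho}}\frac{u^2}{s^2}\le o(1)\|u\|^2_{H^1}.
\]
In the last step we multiplied $u$ by a fixed cutoff function supported in $B_R$ and used Hardy's inequality
\[
\int_a^\infty v^2s^{n-3}\,ds\le\frac4{(n-2)^2}\int_a^\infty v'^2s^{n-1}\,ds ,
\]
valid for all $a>0$ and all $v$ vanishing for large $s$. By (i) and the min-max principle, $\xi_j\le\lambda_j(g^{\rho,\theta})+o(1)$. None of the error terms depends on $\theta$, and the argument is unchanged under a Dirichlet condition on $\partial K$.
\end{proof}

\subsection{The inductive step}

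\begin{prop}\label{prop:step}
Let $K\subset\inn K'$ be pieces, let $g$ be a $k$-regular metric on $K$, and let $0<E<\lambda_{k+1}(g)$. Let $F\subset(0,E)$ be empty or consist of one number that is not an eigenvalue of $g$, and put $l=k+|F|$. Let $\tau,\eps>0$, an integer $m\ge0$, and an open $C^\infty$ neighbourhood $\mathcal U$ of $g$ be given. Then there are $k'\ge l$ and a $k'$-regular metric $g'$ on $K'$ such that
\begin{enumerate}[label=(\alph*)]
\item $\{\lambda_1(g'),\dots,\lambda_l(g')\}=\{\lambda_1(g),\dots,\lambda_k(g)\}\cup F$,
\item $\lambda_{l+1}(g')>E$ and $\lambda_{k'+1}(g')>E+1$,
\item $\lambda_j^D(g')<\lambda_j(g')+\eps$ for $0\le j\le m$,
\item $g'|_K\in\mathcal U$, and $g'$ is $(\tau,\eps)$-thin outside $K$.
\end{enumerate}
\end{prop}

\begin{proof}
Call the elements of $\{\lambda_1(g),\dots,\lambda_k(g)\}\cup F$ the \emph{targets}. Take a family $g_t\in\mathcal U$, $t\in[-\eta,\eta]^k$, as in Lemma \ref{lem:family}. We choose $\eta<\eps$ so small that $0$ and the targets are more than $4\eta$ apart from each other, and that $\lambda_{k+1}(g_t)$ exceeds $E$ and all targets by more than $4\eta$ for every $t$.

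Put $N=\max(m,l+1)$. By Lemma \ref{lem:shell} we can fix $A$ such that $g_t\cup\gamma_A$ is $(\tau,\eps)$-thin outside $K$, and such that its Neumann and Dirichlet eigenvalues of index $j\le N$ are within $\eta/4$ of $\lambda_j(g_t)$. Next we apply Lemma \ref{lem:resonator} in the Euclidean ball of $\gamma_A$, obtaining metrics
\[
G_{t,\theta}=(g_t\cup\gamma_A)^{\rho,\theta}.
\]
We fix $\rho$ so small that the errors in Lemma \ref{lem:resonator}(ii) are less than $\eta/4$ for $j\le N$, that $G_{t,\theta}$ is still $(\tau,\eps)$-thin outside $K$, and that $1/\rho$ exceeds $E+1$ and all $\lambda_N(g_t)+1$. Both $A$ and $\rho$ can be chosen independently of $t$. Indeed, $t$ ranges over a compact set, and by \eqref{eq:quasi} the eigenvalues are equicontinuous in $t$, uniformly in $A$, $\rho$ and $\theta$.

For $j\le N$, both $\lambda_j(G_{t,\theta})$ and $\lambda_j^D(G_{t,\theta})$ now differ by less than $\eta/2$ from the $j$-th member of the ordered list formed by the $\lambda_i(g_t)$ and $\omega(\rho,\theta)$. In particular (c) holds for every $G_{t,\theta}$.

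If $F=\emptyset$ we set $\theta=0$. If $F=\{\mu\}$, Lemma \ref{lem:resonator}(i) provides a compact interval of values of $\theta$ on which $|\omega(\rho,\theta)-\mu|\le\eta$, with the values $\mu+\eta$ and $\mu-\eta$ at its two ends. In both cases the parameters range over a product of $l$ intervals, one for each target. The difference between a target and the corresponding eigenvalue of $G_{t,\theta}$ has opposite signs on the two corresponding faces. By the Poincar\'e--Miranda theorem, some $G=G_{t,\theta}$ satisfies (a). Moreover $\lambda_{l+1}(G)$ exceeds $E$ and all targets.

Let $k'\ge l$ be minimal with $\lambda_{k'+1}(G)>E+1$. Then $\lambda_{k'}(G)<\rho^{-2}$, and $G$ contains a $\rho$-cylinder. Proposition \ref{prop:regular} gives $k'$-regular metrics arbitrarily close to $G$ which still satisfy (a). Conditions (b), (c) and (d) are open, so they persist.
\end{proof}

\section{Passage to the limit}\label{sec:limit}

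An \emph{exhaustion} of an open manifold $M$ is a sequence of pieces $K_m\subset\inn K_{m+1}$, $m\geq 0$, with union $M$. We fix an exhaustion, $C^m$ norms on the tensors on each $K_i$, a number $c\ge1$, and numbers $\tau_m>0$. We put $\eps_m=2^{-m}$.

\begin{defn}\label{def:follows}
A metric $g'$ on $K_{m+1}$ \emph{follows} a metric $g$ on $K_m$ if
\begin{enumerate}
\item $e^{-\eps_m}g<g'<e^{\eps_m}g$ on $K_m$, and $\|g'-g\|_{C^m(K_i)}<\eps_m$ for $i\le m$,
\item $\lambda_j^D(g')<\lambda_j(g')+\eps_m$ for $j\le m$, and
\item $g'$ is $(\tau_m,\eps_m)$-thin outside $K_m$.
\end{enumerate}
\end{defn}

This is an open condition on the pair $(g,g')$. The point of the next proposition is that the intervals are chosen before the sequence.

\begin{prop}\label{prop:intervals}
There are finite families $\mathcal I_m$, $m\ge0$, of nonempty bounded open intervals in $(c+m,\infty)$ with the following property. Let $0=\mu_0<\mu_1<\dots$ tend to infinity, and assume that $\Lambda=\{\mu_1,\mu_2,\dots\}$ meets every interval of every $\mathcal I_m$. Then there are metrics $g_m$ on $K_m$ such that $g_{m+1}$ follows $g_m$ and, for each $j$, we have $\lambda_j(g_m)=\mu_j$ for all large $m$.

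The families are constructed recursively, and the construction of $\mathcal I_m$ uses only the part $K_0\subset\dots\subset K_{m+1}$ of the exhaustion.
\end{prop}

\begin{proof}
Along with the $\mathcal I_m$ we construct compact sets $\mathcal S_m$ of pairs $(g,k)$, where $g$ is a $k$-regular metric on $K_m$ with $\lambda_{k+1}(g)>c+m$. Metrics carry the $C^\infty$ topology and $k$ the discrete one. We start with $\mathcal S_0=\{(g_0,0)\}$, where $g_0$ is any metric scaled so that $\lambda_1(g_0)>c$.

Suppose that $\mathcal S_m$ is given. A \emph{request} is a triple $(g,k,F)$ with $(g,k)\in\mathcal S_m$ in which either $F=\emptyset$, or $F=\{\mu\}$ with
\[
0\le\mu\le m,\qquad|\mu-\lambda_j(g)|\ge\frac1{m+1}\quad\text{for }0\le j\le k.
\]
Its targets are the elements of $\{\lambda_1(g),\dots,\lambda_k(g)\}\cup F$. The requests form a compact space, on which the number $l$ of targets is locally constant and the ordered list of targets is continuous.

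Fix a request $(g,k,F)$. Proposition \ref{prop:step} with $E=c+m$ gives a $k'$-regular metric $g'$ on $K_{m+1}$ which follows $g$ and satisfies (a) and (b). Let $g'_t$, $t\in[-\eta,\eta]^{k'}$, be a family through $g'$ as in Lemma \ref{lem:family}. By openness we can choose $\eta>0$ and a neighbourhood $\mathcal V$ of the request such that:
\begin{itemize}
\item every $g'_t$ satisfies $\lambda_{k'+1}(g'_t)>c+m+1$ and follows the metric of every request in $\mathcal V$;
\item the ordered targets of every request in $\mathcal V$ are within $\eta$ of $\lambda_1(g'),\dots,\lambda_l(g')$, respectively;
\item the intervals $I_j=(\lambda_j(g')-\eta,\lambda_j(g')+\eta)$, $l<j\le k'$, lie in $(c+m,\infty)$.
\end{itemize}
Finitely many such neighbourhoods cover the space of requests. Let $\mathcal S_{m+1}$ be the union of the corresponding families $\{(g'_t,k')\}$, and let $\mathcal I_m$ consist of the corresponding intervals $I_j$. This completes the recursion.

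Now let $\Lambda$ be as in the statement. We choose $(g_m,k_m)\in\mathcal S_m$ inductively so that
\[
\Lambda_m=\{\lambda_1(g_m),\dots,\lambda_{k_m}(g_m)\}\subset\Lambda .
\]
Given $(g_m,k_m)$, let $\mu=\min(\Lambda\setminus\Lambda_m)$. Put $F=\{\mu\}$ if $(g_m,k_m,\{\mu\})$ is a request, and $F=\emptyset$ otherwise. The request $(g_m,k_m,F)$ lies in one of the chosen sets $\mathcal V$. In the associated family we choose $t_1,\dots,t_l$ so that the first $l$ positive eigenvalues of $g'_t$ are the targets. For $l<j\le k'$ we choose $t_j$ so that $\lambda_j(g'_t)\in I_j\cap\Lambda$. Then $(g_{m+1},k_{m+1})=(g'_t,k')$ satisfies $\Lambda_m\cup F\subset\Lambda_{m+1}\subset\Lambda$.

The union of the $\Lambda_m$ is $\Lambda$. Otherwise, let $\mu$ be the least element of $\Lambda$ outside this union. For large $m$ it is the least element of $\Lambda\setminus\Lambda_m$, it is at most $m$, and its distance from every other $\mu_j$ is at least $1/(m+1)$. It then belongs to $\Lambda_{m+1}$, a contradiction. Thus for each $j$ and all large $m$ we have $\{\mu_1,\dots,\mu_j\}\subset\Lambda_m\subset\Lambda$, which means that $\lambda_j(g_m)=\mu_j$.
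\end{proof}

\begin{prop}\label{prop:limit}
The metrics $g_m$ of Proposition \ref{prop:intervals} converge, smoothly on compact sets, to a Riemannian metric $g$ of finite volume on $M$. We have $H^1_0(M,g)=H^1(M,g)$, and the Laplacian with this form domain has discrete spectrum with eigenvalues $\mu_0,\mu_1,\dots$. If all $\tau_m$ equal $1$, then $g$ is complete.
\end{prop}

\begin{proof}
Convergence follows from Definition \ref{def:follows}(i), which also gives
\begin{equation}\label{eq:tail}
e^{-2\eps_m}g_m\le g\le e^{2\eps_m}g_m\qquad\text{on }K_m .
\end{equation}
So $g$ is positive definite, and by thinness its volume is finite. If all $\tau_m$ equal $1$, each path from $K_m$ to $\partial K_{m+1}$ has $g$-length at least $e^{-1}$, and therefore $g$ is complete.

By \eqref{eq:quasi}, \eqref{eq:tail} and Definition \ref{def:follows}(ii), both $\lambda_j(g|_{K_m})$ and $\lambda_j^D(g|_{K_m})$ tend to $\mu_j$. Let $\sigma_j\le\sigma_j^D$ be the min-max values of the energy on $H^1(M,g)$ and on $H^1_0(M,g)$. Extension by zero shows that $\sigma^D_j\le\lambda_j^D(g|_{K_m})$, so $\sigma_j^D\le\mu_j$. Conversely, let $V\subset H^1(M,g)$ have dimension $j+1$. The Rayleigh quotient of $u|_{K_m}$ converges to that of $u$, uniformly on the unit sphere of $V$. Hence its maximum on $V$ is at least $\lim\lambda_j(g|_{K_m})=\mu_j$.

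We conclude that $\sigma_j=\sigma_j^D=\mu_j$ for all $j$. As $\mu_j\to\infty$, both forms have discrete spectrum with these eigenvalues. By induction on $j$, the $j$-th eigenfunction of the form on $H_0^1$ minimizes the Rayleigh quotient in $H^1$ orthogonally to the previous ones, so it is an eigenfunction of the form on $H^1$ too. Hence the two operators, and their form domains, coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first organize the open $n$-manifolds into a tree. Given a piece $K$, consider the compact manifolds $W$ that can be glued to $K$ along all of $\partial K$ so as to give a piece. Up to diffeomorphism relative to $\partial K$ there are countably many, because there are countably many compact manifolds and countably many isotopy classes of gluing maps. Enumerate them as $W_0,W_1,\dots$ with $W_0=[0,1]\times\partial K$. For the piece $K\cup W_0$, whose boundary is again $\partial K$, we use the same enumeration.

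Let $\mathcal T_n$ be the tree with root $K_0=D^n$ in which a node $K_m$ of depth $m$ has the children $K_m\cup W_i$, $0\le i\le m$. It has finitely many nodes of each depth. Every open $n$-manifold is diffeomorphic to the union of a branch. To see this, start with any exhaustion whose first member is a disc, and before each step insert collars until the required $W_i$ is allowed.

For each pair of integers $c\ge n\ge3$, carry out the recursion of Proposition \ref{prop:intervals} along $\mathcal T_n$, with $\tau_m=1$. Let $\mathcal I$ be the collection of all resulting intervals. For given $c$ and $m$ there are finitely many of them, and they lie in $(c+m,\infty)$. Hence only finitely many members of $\mathcal I$ meet any bounded set. We can therefore define a positive nonincreasing function by
\[
\delta(x)=\min\Big(\{1\}\cup\big\{\tfrac12\operatorname{length}(I)\ \big|\ I\in\mathcal I,\ I\cap[0,x+1]\ne\emptyset\big\}\Big).
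\]

Suppose that \eqref{eq:dense} holds for $j\ge j_0$, and let $(a,a')\in\mathcal I$ with $a\ge\mu_{j_0}$. Choose $j$ with $\mu_j\le a<\mu_{j+1}$. Then $a<\mu_j+1$, so $\delta(\mu_j)<a'-a$, and thus $\mu_{j+1}\in(a,a')$. Given an open $n$-manifold $M$, choose an integer $c\ge\max(n,\mu_{j_0})$. The sequence then meets all intervals constructed for this $c$ along a branch with union $M$. Propositions \ref{prop:intervals} and \ref{prop:limit} give the required metric.
\end{proof}

\begin{rem}\label{rem:necessary}
Some condition on the gaps is unavoidable. On a complete manifold with discrete spectrum, let $f$ be a smooth local solution of $|df|=1$, and let $\chi\neq0$ be a smooth function with compact support in its domain. With the nonnegative Laplacian $\Delta$ we have $\|(\Delta-\xi^2)(\chi e^{i\xi f})\|_{L^2}=O(\xi)$ as $\xi\to\infty$. By the spectral theorem, $\mu_{j+1}-\mu_j=O(\sqrt{\mu_j})$.

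Furthermore, comparison with the Dirichlet spectrum of a ball gives $\mu_j=O(j^{2/n})$. So the counting function of any spectrum as in Corollary \ref{cor:iso} must grow faster than every polynomial.
\end{rem}

\section{Extension to closed manifolds}\label{sec:extensions}

By Weyl's law and Remark \ref{rem:necessary}, the sequences in Theorem \ref{thm:main} are not spectra of smooth metrics on closed manifolds. One singular point is enough to remove this obstruction.

\begin{thm}\label{thm:closed}
The function $\delta$ in Theorem \ref{thm:main} can be chosen so that, for every sequence as in that theorem, the following holds as well. Let $M$ be a closed connected manifold of dimension $n\ge3$, and let $p\in M$. Then there is a smooth metric $g$ of finite volume on $M\setminus\{p\}$ such that
\begin{enumerate}
\item the identity extends to a homeomorphism from $M$ to the metric completion of $g$, and
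\item $H^1_0=H^1$ for $g$, and the Laplacian with this form domain has discrete spectrum with eigenvalues exactly $\mu_0,\mu_1,\dots$.
\end{enumerate}
\end{thm}

\begin{proof}
In the proof of Theorem \ref{thm:main}, carry out the recursions a second time with $\tau_m=2^{-m}$, and add the resulting intervals to $\mathcal I$. Still only finitely many of them meet any bounded set, so $\delta$ can be defined as before. The manifold $M\setminus\{p\}$ is the union of a branch in which, for large $m$, the piece $K_m$ is the complement of an open ball around $p$. Propositions \ref{prop:intervals} and \ref{prop:limit} give a metric of finite volume satisfying (ii).

For large $m$ the boundary $\partial K_m$ is connected. By thinness and \eqref{eq:tail}, the shell $K_{m+1}\setminus\inn K_m$ then has $g$-diameter $O(2^{-m})$. Hence the diameter of the complement of $K_m$ in $M\setminus\{p\}$ tends to zero. The completion therefore adds exactly one point, and these complements form a basis of its punctured neighbourhoods. This proves (i).
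\end{proof}

\end{document}
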